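\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\ww}{\langle w\rangle}
\newcommand{\xx}{\langle x-x_0\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Continuation criteria for the Landau equation]{Continuation from the mass density alone, and scale-invariant criteria for the Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spatially inhomogeneous Landau equation with soft potentials, $\gamma\in[-3,0)$, for large initial data that may have vacuum regions. For $\gamma\in(-2,0)$, we show that a solution continues as long as its mass density is bounded, with no assumption on the energy. It is even enough that the supremum of the mass density belong to $L^{2/(2+\gamma)}$ in time. This is one of a family of scale-invariant criteria that covers all soft potentials, including the Coulomb case, and contains the unweighted Prodi--Serrin conditions $f\in L^r_tL^\infty_xL^q_v$ with $2/r+3/q=5+\gamma$ and $1\le r<\infty$. For $\gamma=-2$, we prove that bounds on the mass, energy, and entropy densities prevent blow-up. The main step is a lower bound for $f$ that needs no pointwise upper bound on the diffusion matrix. It comes from combining compensated integrability with the entropy dissipation of the adjoint equation.
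\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Landau equation}
The subject of this paper is the equation
\begin{equation}\label{e:landau}
\partial_t f+v\cdot\nabla_x f=\nabla_v\cdot(\bar a\nabla_v f-\bar b f)=\tr(\bar aD_v^2f)+\bar c f
\end{equation}
for a density $f(t,x,v)\ge0$ with $x,v\in\R^3$. The coefficients are
\[
\bar a=a*_vf,\qquad a(z)=|z|^{\gamma}\big(|z|^2I-z\otimes z\big),\qquad \bar b_i=\partial_{v_j}\bar a_{ij},\qquad \bar c=-\nabla_v\cdot\bar b ,
\]
and $\gamma\in[-3,0)$. Explicitly, $\bar b=-2(|z|^\gamma z)*_vf$, while $\bar c=2(3+\gamma)|z|^\gamma*_vf$ if $\gamma>-3$ and $\bar c=8\pi f$ in the Coulomb case $\gamma=-3$. The mass, energy, and entropy densities are
\[
M(t,x)=\int f\dd v,\qquad E(t,x)=\int|v|^2f\dd v,\qquad H(t,x)=\int f\log f\dd v .
\]

Whether large solutions of \eqref{e:landau} can blow up is an open problem. Henderson, Snelson, and Tarfulea \cite{HST} proved that for $\gamma\in(-2,0)$ a solution continues as long as $M$ and $E$ are bounded. For $\gamma\le-2$ they also require bounds on $f$ itself and on a further moment. Here we remove the energy from this criterion, replace the bound in time by a scale-invariant integral, and extend the result to all soft potentials.

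\subsection{Main results}
We use the class of solutions of \cite{HST}. Write $\vv=(1+|v|^2)^{1/2}$. We call $f_{in}\ge0$ \emph{admissible} if:
\begin{itemize}
\item $e^{\rho_0\vv^2}f_{in}\in H^4_{\rm ul}(\R^6)$ for some $\rho_0>0$, where ``ul'' means that the norm is taken over unit balls in $x$, uniformly in their centers;
\item $f_{in}$ is \emph{well-distributed}: there are $R_1,r_1,\delta_1>0$ such that, for every $x$, we have $f_{in}\ge\delta_1$ on a set $B_{r_1}(x')\times B_{r_1}(v')$ with $|x'-x|<R_1$ and $|v'|<R_1$.
\end{itemize}
The second condition allows vacuum regions, and it holds for all nonzero continuous data that are periodic in $x$. Let $f$ be the solution constructed in \cite{HST}, and let $T_*$ be its maximal time of existence.

\begin{theorem}\label{t:mass}
Let $\gamma\in(-2,0)$ and let $f_{in}$ be admissible. If $T_*<\infty$, then
\[
\int_0^{T_*}\|M(t,\cdot)\|_{L^\infty(\R^3)}^{2/(2+\gamma)}\dd t=\infty .
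\]
In particular, the solution continues as long as its mass density is bounded.
\end{theorem}

For these potentials, then, every singularity is an implosion: it cannot occur through the temperature or the bulk velocity alone. Theorem \ref{t:mass} is the case $\kappa=0$ of the next result, which is stated in terms of the mass carried by balls of velocities. For $\kappa\in[0,3]$, let
\[
M_\kappa(t)=\sup_{x,v\in\R^3,\ \sigma>0}\ \sigma^{-\kappa}\int_{B_\sigma(v)}f(t,x,w)\dd w .
\]

\begin{theorem}\label{t:main}
Let $\gamma\in[-3,0)$ and let $f_{in}$ be admissible. Suppose $1\le r<\infty$ and $\kappa:=\frac2r-2-\gamma\ge0$. If $T_*<\infty$, then
\begin{equation}\label{e:criterion}
\int_0^{T_*}M_\kappa(t)^r\dd t=\infty .
\end{equation}
In particular, if $T_*<\infty$, then $f\notin L^r((0,T_*);L^\infty_xL^q_v)$ whenever
\[
\frac2r+\frac3q=5+\gamma,\qquad 1\le r<\infty,\qquad 1\le q\le\infty .
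\]
\end{theorem}

No weight, moment, or separate mass bound is assumed. In the Coulomb case, for example, a bound in $L^{2q/(2q-3)}_tL^\infty_xL^q_v$ for one $q\in(3/2,\infty)$ prevents blow-up. The integral in \eqref{e:criterion} is invariant under $f\mapsto\sigma^{5+\gamma}f(\sigma^2t,\sigma^3x,\sigma v)$, the scaling of \eqref{e:landau} that preserves the size of $\bar a$.

When $\gamma=-2$, the mass corresponds to the excluded exponent $r=\infty$. In this case the three hydrodynamic bounds are enough.

\begin{theorem}\label{t:minus2}
Let $\gamma=-2$ and let $f_{in}$ be admissible. If $T_*<\infty$, then at least one of $M$, $E$, $H$ is unbounded above on $[0,T_*)\times\R^3$.
\end{theorem}

We do not settle the endpoint $r=\infty$ of Theorem \ref{t:main}, which arises for $\gamma\le-2$. Nor do we decide whether the hydrodynamic bounds suffice when $\gamma<-2$, where they are supercritical for the scaling above. Since no singular solution is known for soft potentials, we claim that our exponents are critical for the scaling, and not that they are necessary.

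\subsection{Related work}
The criterion of \cite{HST} rests on the conditional regularity theory of \cite{GIMV,CSS,HS}. It was extended in \cite{HST2} to rough, well-distributed data with polynomial decay. There the condition is a bound on $M+E$ if $\gamma\in(-2,0)$. If $\gamma\le-2$, it is a bound on $M+\|f\|_{L^q_v}$ with $q>3/(3+\gamma)$, or $q=\infty$ when $\gamma=-3$. For $\gamma\in[-3,-2]$, Snelson and Solomon \cite{SS} lowered this to $q>3/(5+\gamma)$, assuming uniform bounds on the $L^q_v$ norm, the mass, and a moment of small positive order. They asked for a Prodi--Serrin criterion in mixed norms, like those known for the homogeneous equation \cite{ABDL,GL}. Theorem \ref{t:main} provides one.

Golding, Henderson, and Silvestre \cite{GHS}, following \cite{GH}, proved that a solution continues while $\int\|\vv^{3+\gamma}f(t)\|_{L^\infty}\dd t$ is finite. Their theorem allows polynomially decaying data, assumes no lower bound, and also covers the Boltzmann equation. Since $M_{-\gamma}\lesssim\|\vv^{3+\gamma}f\|_{L^\infty}$, for admissible data it follows from the case $r=1$ of Theorem \ref{t:main}, and for $\gamma=-3$ it coincides with that case. The other criteria above follow, for admissible data, from the cases $r>1$ and interpolation. To our knowledge, no earlier criterion involves only the mass, or reaches the critical line for any $r>1$.

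The homogeneous equation does not blow up \cite{GS}. The inhomogeneous equation does have implosion singularities for $\gamma\in(\sqrt3,2]$, outside the physical range \cite{BCGJVY}.

\subsection{Proof ideas}
A mass bound does not control $\bar a$, because $\bar a$ involves a moment of order $2+\gamma$. Very fast particles could heat the slow ones and destroy the lower bound on $f$, and with it the ellipticity of $\bar a$. We show that this does not happen.

All velocity moments propagate after integration in $x$ (Lemma \ref{l:moments}), so fast particles have appreciable density only on a small set of positions. We must show that the backward stochastic trajectories used in \cite{HST} spend little time in this set. Their law $\mu$ solves the adjoint equation, which conserves mass and momentum. Serre's compensated integrability \cite{Serre} therefore says that $\mu$ can concentrate in $x$ only where its velocity distribution lies close to a plane. But a fast particle scatters $\mu$ along spheres, so a nearly planar distribution dissipates a great deal of entropy (Lemma \ref{l:sphere}). The available entropy is only logarithmic in the ellipticity constant (Proposition \ref{p:entropy}), and this closes the estimate.

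For the upper bound we compare $f$ with a barrier that has a steep front at a large speed. An $L^p$ estimate shows that the set where $f$ is comparable to the barrier is very small. The entropy bound shows that this set cannot be so small near a contact point.

Several ingredients adapt known ideas. Proposition \ref{p:entropy} follows the entropy method of Nash \cite{Nash}; see \cite{HLW} for a different kinetic Nash inequality. Rotation fields were used to exploit the Landau entropy dissipation in \cite{D}. Lemma \ref{l:form} is an $\eps$-Poincar\'e inequality in the sense of \cite{GG}. Exponential weights in $L^p$ estimates go back to \cite{Davies}, and barriers that also control the coefficients appear in \cite{SS,GHS}.

\subsection{Organization of the paper}
Section \ref{s:prelim} contains the coefficient and moment estimates, and Section \ref{s:adjoint} studies the adjoint equation. The lower and upper bounds for $f$ are proved in Sections \ref{s:lower} and \ref{s:upper}. The theorems are deduced in Section \ref{s:cont}.

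\section{Preliminaries}\label{s:prelim}

In Sections \ref{s:prelim}--\ref{s:upper}, $f\ge0$ is a smooth solution of \eqref{e:landau} on $[0,T)\times\R^6$. For each $T'<T$, we assume that all the functions $\vv^k\partial^\beta f$ are bounded on $[0,T']\times\R^6$, and that $f$ has a positive lower bound on $[0,T']\times\R^3\times B_1$. These assumptions are only qualitative. We also assume that, for some $\delta_0\in(0,1)$,
\begin{equation}\label{e:data}
\delta_0e^{-\vv^5/\delta_0}\le f(0,x,v)\le\delta_0^{-1}e^{-\delta_0|v|^2}.
\end{equation}
Except in Section \ref{s:r1}, one of the following two hypotheses is in force.
\begin{enumerate}[(A)]
\item We have $1<r<\infty$ and $\kappa=\frac2r-2-\gamma\ge0$, and $F=1+M_\kappa$ satisfies $\int_0^TF^r\dd t\le B$.
\item We have $\gamma=-2$, and $T,M,E,H\le B$. In this case we set $F=1+M_0$ and $r=2$.
\end{enumerate}
In both cases $F\ge1$ is continuous and $T\le\int_0^TF^r\dd t\lesssim1$. Implied constants depend on $\gamma,r,B,\delta_0$, and on exponents such as $k$ and $p$ when these occur. We write $r'=r/(r-1)$ and $\nabla=\nabla_v$, and set
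\[
\cL=\partial_t+v\cdot\nabla_x-\tr(\bar aD_v^2\,\cdot\,),\qquad\text{so that }\ \cL f=\bar cf\ge0 .
\]

Under (A), we have $\gamma+2+\kappa=2/r\in(0,2)$. Summing over dyadic shells gives, for all $\sigma>0$,
\begin{equation}\label{e:shells}
\int_{|v-w|\le\sigma}|v-w|^{\gamma+2}f(w)\dd w\lesssim F\sigma^{2/r},\qquad
\int_{|v-w|\ge\sigma}|v-w|^{\gamma}f(w)\dd w\lesssim F\sigma^{2/r-2}.
\end{equation}
Hence, for $\sigma\ge1\ge d>0$,
\begin{equation}\label{e:basic}
\begin{gathered}
\int_{|v-w|\le\sigma}|v-w|^{\gamma+2}f(w)\dd w\lesssim F\sigma^2,\qquad \int_{B_\sigma}f\dd w\lesssim F\sigma^3,\\
\int_{|v-w|\ge d}|v-w|^\gamma f(w)\dd w\lesssim Fd^{-2}.
\end{gathered}
\end{equation}
Under (B), the bounds \eqref{e:basic} are immediate.

We also recall the ellipticity bound of \cite[Lemma 4.3]{HST}. If $f(t,x,\cdot)\ge\ell$ on $B_1$, then
\begin{equation}\label{e:elliptic}
\xi\cdot\bar a\xi\ge\ell\int_{B_1}|v-w|^\gamma|(v-w)\times\xi|^2\dd w\gtrsim\ell\vv^\gamma\big(|\xi|^2+|v\times\xi|^2\big).
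\end{equation}

\begin{lemma}\label{l:form}
Suppose $f(t,x,\cdot)\ge\ell$ on $B_1$, and let $\ell,\eps\in(0,1]$ and $R\ge1$. If $u\in C^1(\R^3)$ is supported in $\{|v|\le4R\}$, then
\[
\int\bar cu^2\dd v\le\eps\int\bar a\nabla u\cdot\nabla u\dd v+C_{\eps,\ell}R^{3(r-1)}F^r\int u^2\dd v .
\]
\end{lemma}

\begin{proof}
Assume (A). We first claim that $\int_{B_\sigma(v)}\bar c\lesssim F\sigma^{1+2/r}$ for every ball. For $\gamma=-3$ this is the definition of $M_\kappa$. For $\gamma>-3$, the part of $f$ in $B_{2\sigma}(v)$ contributes $O(F\sigma^{\kappa}\sigma^{3+\gamma})$, and the rest is bounded by \eqref{e:shells}.

Let $V$ be the convolution of $\bar c$ with $e^{-|z|/\sigma}/(4\pi|z|)$, so that $-\Delta V+\sigma^{-2}V=\bar c$. By the claim and a dyadic sum, $0\le V\le S:=CF\sigma^{2/r}$. Expanding $\int|\nabla u-u\nabla\log(V+S)|^2\ge0$ gives $\int u^2(-\Delta V)/(V+S)\le\int|\nabla u|^2$. Therefore
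\[
\int\bar cu^2\le2S\int\frac{\bar cu^2}{V+S}\le2S\int\big(|\nabla u|^2+\sigma^{-2}u^2\big).
\]
By \eqref{e:elliptic}, $\bar a\gtrsim\ell R^{-3}I$ on the support of $u$. We choose $\sigma$ so that $S$ is a small multiple of $\eps\ell R^{-3}$. Then $S\sigma^{-2}\approx S^{1-r}F^r$, and the lemma follows.

Now assume (B), so that $\bar c=2|z|^{-2}*f$. Fix $w\ne0$, and split vectors into components parallel and perpendicular to $w$. For $v\in B_2(w)$, \eqref{e:elliptic} gives
\[
\xi\cdot\bar a\xi\gtrsim\ell\ww^{-2}\big(|\xi|^2+|w\times\xi|^2\big)=\ell\big(|\xi_\perp|^2+\ww^{-2}|\xi_\parallel|^2\big).
\]
Let $U$ be the product of $u$ with a standard cutoff between $B_1(w)$ and $B_2(w)$. We use $|z|^{-2}\le|z_\perp|^{-3/2}|z_\parallel|^{-1/2}$ and the fractional Hardy inequalities of order $3/4$ in $\R^2$ and $1/4$ in $\R$. They give
\begin{align*}
\int_{B_1(w)}\frac{u^2}{|v-w|^2}\dd v&\lesssim\int|\xi_\perp|^{3/2}|\xi_\parallel|^{1/2}|\hat U|^2\dd\xi
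\le\ww^{1/2}\int\big(|\xi_\perp|^2+\ww^{-2}|\xi_\parallel|^2\big)|\hat U|^2\dd\xi\\
&\lesssim\ell^{-1}\ww^{1/2}\int(\bar a\nabla u\cdot\nabla u+u^2)\dd v .
\end{align*}
We apply this where $f(w)>\Lambda\ge2$. The regions $f(w)\le\Lambda$ and $|v-w|\ge1$ are estimated directly, and we obtain
\[
\int\bar cu^2\lesssim(\Lambda+M)\int u^2+\ell^{-1}\Big(\int_{\{f>\Lambda\}}\ww^{1/2}f\dd w\Big)\int(\bar a\nabla u\cdot\nabla u+u^2).
\]
The bounds on $M$, $E$, and $H$ imply $\int f|\log f|\dd v\lesssim1$. By H\"older's inequality, the factor in parentheses is then $O((\log\Lambda)^{-3/4})$. It remains to take $\Lambda$ large.
\end{proof}

\begin{lemma}\label{l:moments}
For every $k\ge0$, $x_0\in\R^3$, and $t<T$, we have $\iint\xx^{-4}\vv^kf\dd x\dd v\lesssim1$.
\end{lemma}

\begin{proof}
We may assume $k\ge2$. Let $W=\vv^{k+4}(\vv^2+|x-x_0|^2)^{-2}$. Then
\[
\xx^{-4}\vv^k\le W\le\xx^{-4}\vv^{k+4},\qquad|v\cdot\nabla_xW|\le2W,\qquad|D_v^2W|\lesssim\vv^{-2}W,
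\]
and $\vv^{-2}W$ is a nondecreasing function of $|v|$. Write $z=v-w$. Integrating by parts and symmetrizing, we find that the integral in $v$ of $W$ against the right side of \eqref{e:landau} equals
\[
\frac12\iint f(v)f(w)\Big[a(z):\big(D^2W(v)+D^2W(w)\big)-4|z|^\gamma z\cdot\big(\nabla W(v)-\nabla W(w)\big)\Big]\dd w\dd v .
\]
By symmetry it suffices to consider $|w|\le|v|$. There the bracket is $O(|z|^{\gamma+2}\vv^{-2}W(v))$, and $|z|\le2\vv$. By \eqref{e:basic}, the whole expression is $O(F\int fW\dd v)$. Thus $\frac{d}{dt}\iint fW\lesssim F\iint fW$, and Gr\"onwall's inequality concludes the proof.
\end{proof}

\section{The adjoint equation}\label{s:adjoint}

Fix $t_0\in(0,T)$, a point $(x_0,v_0)$, and a probability density $\mu_0\in C_c^\infty(B_1(x_0)\times B_1(v_0))$. Let $\lambda\in(0,1]$ be such that
\begin{equation}\label{e:lambda}
\bar a\ge\lambda\vv^\gamma I\quad\text{on }[0,t_0]\times\R^6 .
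\end{equation}
Such a $\lambda$ exists by \eqref{e:elliptic}. Apart from the qualitative construction in Lemma \ref{l:adjoint}, no implied constant in Sections \ref{s:adjoint} and \ref{s:lower} depends on these choices. We consider
\begin{equation}\label{e:adjoint}
\partial_s\mu-v\cdot\nabla_x\mu=\partial_{v_i}\partial_{v_j}(\bar a_{ij}\mu)=\nabla\cdot(\bar a\nabla\mu+\bar b\mu),\qquad 0\le s\le t_0,
\end{equation}
with initial value $\mu_0$. Whenever $f$, $F$, or the coefficients appear together with $\mu_s=\mu(s,\cdot,\cdot)$, they are evaluated at time $t_0-s$. Set
\[
y(s)=\iint\vv^2\mu_s,\qquad Y=\sup_{[0,t_0]}y,\qquad\cH(s)=\iint\mu_s\log\mu_s,\qquad\cD(s)=\iint\frac{\bar a\nabla\mu_s\cdot\nabla\mu_s}{\mu_s}.
\]

\begin{lemma}\label{l:adjoint}
Equation \eqref{e:adjoint} has a smooth solution such that the $\mu_s$ are probability densities and form a bounded subset of the Schwartz space. If $U$ is $C^1$ in $(t,x)$ and $C^2$ in $v$, and $U$ and these derivatives grow at most polynomially, then
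\begin{equation}\label{e:dual}
\frac{d}{ds}\iint U(t_0-s)\mu_s=-\iint(\cL U)(t_0-s)\mu_s .
\end{equation}
Moreover, for $s_1<s_2$ and all $s$,
\begin{equation}\label{e:Hdec}
\cH(s_2)+\int_{s_1}^{s_2}\cD\dd s\le\cH(s_1),\qquad\iint\xx^2\mu_s\lesssim Y .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_n(v)$ be a standard cutoff at scale $n$. In the first form of \eqref{e:adjoint}, replace $\bar a$ by $\chi_n\bar a+(1-\chi_n)I$, replace $v\cdot\nabla_x$ by $\chi_nv\cdot\nabla_x$, and add $n^{-1}\Delta_x\mu$. This uniformly parabolic problem has a nonnegative Schwartz solution of mass one. Uniformly in $n$, the new matrix satisfies \eqref{e:lambda}. It is $O(\vv^2)$, its divergence is $O(\vv)$, its double divergence is bounded, and all its derivatives grow at most polynomially.

Let $\nu$ solve the same equation with a source $\nabla\cdot G+G_0$, and let $W=(1+|x|^2+|v|^2)^k$. Testing against $\nu W$ gives
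\[
\frac d{ds}\iint\nu^2W+c\iint\vv^{\gamma}|\nabla\nu|^2W\le C\iint\big(\nu^2+\vv^3|G|^2+G_0^2\big)W,
\]
with $c,C>0$ independent of $n$. Take $\nu=\partial_x^\alpha\partial_v^\beta\mu$. Then $G$ involves only the derivatives $\partial_x^{\alpha'}\partial_v^{\beta'}\mu$ with $(\alpha',\beta')<(\alpha,\beta)$, together with their $v$-gradients. The term $G_0$ involves only derivatives with fewer than $|\beta|$ differentiations in $v$. Induction on $|\beta|$, and for each $|\beta|$ on $|\alpha|$, bounds all weighted Sobolev norms. We may therefore let $n\to\infty$.

Identity \eqref{e:dual} is an integration by parts. Applied to $\xx^2$, it shows that $(\iint\xx^2\mu_s)^{1/2}$ has derivative at most $Y^{1/2}$, which gives the second bound in \eqref{e:Hdec}. For the first, let $J_\eps(\mu)=\mu-\eps\log(1+\mu/\eps)\ge0$. Since $\nabla\cdot\bar b=-\bar c$,
\[
\frac{d}{ds}\iint\big[(\mu+\eps)\log(\mu+\eps)-\eps\log\eps\big]=-\iint\frac{\bar a\nabla\mu\cdot\nabla\mu}{\mu+\eps}-\iint\bar cJ_\eps(\mu).
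\]
Drop the last term, integrate in $s$, and let $\eps\to0$.
\end{proof}

Let $\rho(s,x)=\int\mu\dd v$. Where $\rho>0$, let $g=\mu/\rho$ be the conditional law of the velocity, and let $m(s,x)=\int\vv^2g\dd v$. Denote by $\Theta(s,x)$ the covariance matrix of $g$, and by $\delta(s,x)^2$ its smallest eigenvalue. We will use the following result.

\begin{theorem}[Serre {\cite[Theorem 3.1]{Serre}}]\label{t:serre}
Let $A=\left(\begin{smallmatrix}\rho&j^{T}\\ j&\Sigma\end{smallmatrix}\right)$ be a symmetric, positive semidefinite $4\times4$ matrix field on $(0,t_0)\times\R^3$. Suppose that $A\in L^1\cap L^{4/3}_{\rm loc}$ and that its rows are divergence free in $(s,x)$. Then, with a universal constant $C$,
\[
\int_0^{t_0}\!\!\int(\det A)^{1/3}\dd x\dd s\le C\big(\|j(0)\|_{L^1}+\|j(t_0)\|_{L^1}\big)\|\rho(0)\|_{L^1}^{1/3}.
\]
\end{theorem}

The term $\partial_{v_i}\partial_{v_j}(\bar a_{ij}\mu)$ integrates to zero against $1$ and $v$. Hence $A=\int(1,-v)\otimes(1,-v)\mu\dd v$ is divergence free. Since $\det A=\rho^4\det\Theta\ge\rho^4\delta^6$, we obtain
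\begin{equation}\label{e:serre}
\int_0^{t_0}\!\!\int\rho^{4/3}\delta^2\dd x\dd s\lesssim Y^{1/2}\le Y .
\end{equation}

The next estimate is independent of the initial entropy, and $Y$ is its only link to the size of $\bar a$.

\begin{proposition}\label{p:entropy}
For $s\in(0,t_0]$ and any set $S\subset\R^6$ of finite positive measure,
\begin{equation}\label{e:set}
\mu_s(S)\log\frac1{|S|}\le37\log\frac{Y}{\lambda\min\{s,1\}}+C,
\end{equation}
where $\mu_s(S)=\iint_S\mu_s$ and $C\lesssim1$. Furthermore,
\begin{equation}\label{e:sD}
\int_0^{t_0}s\,\cD(s)\dd s\lesssim1+\log(Y/\lambda).
\end{equation}
\end{proposition}

\begin{proof}
Let $h=\int g\log g\dd v$ and $i=\int\vv^\gamma|\nabla g|^2/g\dd v$. The Sobolev inequality for $\vv^{\gamma/2}\sqrt g$ gives $\int\vv^{3\gamma}g^3\lesssim(1+i)^3$. By Jensen's inequality,
\[
h=\frac12\int g\log(\vv^{3\gamma}g^2)+\frac{3|\gamma|}4\int g\log\vv^2\le\frac32\log(1+i)+\frac94\log m+C .
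\]
Gaussians minimize $h$ for a given covariance, and $\det\Theta\le\delta^2m^2$. Hence $-\log\delta\le h+\log m+C$. Put $N(s)=\int\rho^{4/3}\delta^2\dd x$, and note that $\int\rho i\dd x\le\cD/\lambda$ and $\int\rho m\dd x\le Y$. Applying Jensen's inequality in $x$, we find
\begin{align*}
\cH&=3\int\rho\log(\rho^{1/3}\delta^2)-6\int\rho\log\delta+\int\rho h
\le3\log N+7\int\rho h+6\int\rho\log m+C\\
&\le3\log N+11\log(1+\cD/\lambda)+22\log Y+C .
\end{align*}

Let $s\le\min\{1,t_0\}$, and let $G=e^{\cH/11}$, which is nonincreasing. By \eqref{e:serre}, we have $N\lesssim Y/s$ on a subset of $[0,s]$ of measure $s/2$. On this subset, $G\lesssim s^{-1}Y^3(1+\cD/\lambda)$. If $G(s)$ exceeds a large multiple of $Y^3/s$, it follows that
\[
(1/G)'\ge\frac{\cD}{11G}\gtrsim\frac{\lambda s}{Y^3}
\]
almost everywhere on the subset, so that $1/G(s)\gtrsim\lambda s^2/Y^3$. In either case $G(s)\lesssim Y^3/(\lambda s^2)$. By monotonicity,
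\begin{equation}\label{e:Hup}
\cH(s)\le33\log\frac{Y}{\lambda\min\{s,1\}}+C\qquad\text{for all }s\in(0,t_0].
\end{equation}

Next, the relative entropy of $\mu_s$ with respect to the probability density
\[
\tfrac12|S|^{-1}\mathbf 1_S+\tfrac12\pi^{-4}\xx^{-4}\vv^{-4}
\]
is nonnegative. With \eqref{e:Hdec} and Jensen's inequality, this gives
\[
\mu_s(S)\log(1/|S|)\le\cH(s)+4\log Y+C,
\]
and \eqref{e:set} follows. Taking $|S|=1$ shows that $\cH\ge-4\log Y-C$. Finally, $\int_0^{t_0}s\cD\dd s\le\int_0^{t_0}(\cH(s)-\cH(t_0))\dd s$, so \eqref{e:Hup} implies \eqref{e:sD}.
\end{proof}

\section{Lower mass bounds}\label{s:lower}

The goal of this section is the following estimate.

\begin{proposition}\label{p:lower}
Under (A) or (B), we have $f\gtrsim1$ on $[0,T)\times\R^3\times B_1$.
\end{proposition}

Collisions with particles of velocity $w$ produce diffusion only along the spheres centered at $w$. Because these spheres are curved, that diffusion still detects concentration near any plane.

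\begin{lemma}\label{l:sphere}
Let $g$ be a Schwartz probability density on $\R^3$, and let $\delta^2$ be the smallest eigenvalue of its covariance matrix. If $|w|^2\ge8\int\vv^2g$, then
\[
\delta^{-2/3}\lesssim1+|w|^3\int\frac{a(v-w)\nabla g\cdot\nabla g}{g}\dd v .
\]
\end{lemma}

\begin{proof}
Write $z=v-w$ and $\Omega=\{|z|<2|w|\}$. The fields $Z_k=(e_k\times z)\cdot\nabla$, $k=1,2,3$, are divergence free and tangent to $\partial\Omega$. Since $a(z)\nabla g\cdot\nabla g=|z|^\gamma\sum_k(Z_kg)^2$ and $|w|\ge1$,
\[
J:=\sum_k\int_\Omega\frac{(Z_kg)^2}{g}\lesssim|w|^3\int\frac{a(z)\nabla g\cdot\nabla g}{g}.
\]
Let $n$ be a unit eigenvector for $\delta^2$. Set $l=n\cdot(v-\int v'g(v')\dd v')$ and $\zeta=n\cdot z$, so that $\int l^2g=\delta^2$. We have $Z_kl=Z_k\zeta=e_k\cdot(z\times n)$ and $\sum_kZ_k^2\zeta=-2\zeta$. Thus, for $\varphi=l$ or $\varphi=\zeta$,
\[
\sum_kZ_k(\varphi Z_k\zeta)=|z\times n|^2-2\varphi\zeta .
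\]
Integrating against $g$ over $\Omega$ and using the Cauchy--Schwarz inequality, we get
\[
\Big|\int_\Omega\big(|z\times n|^2-2\varphi\zeta\big)g\Big|\le J^{1/2}\Big(\int_\Omega\varphi^2|z\times n|^2g\Big)^{1/2}.
\]
Let $X=\int_\Omega|z\times n|^2g$. The choice $\varphi=l$ gives $X\lesssim|w|\delta(1+J)^{1/2}$. The choice $\varphi=\zeta$ gives
\[
\int_\Omega|z|^2g=X+\int_\Omega\zeta^2g\le\tfrac32X+|w|J^{1/2}X^{1/2}.
\]
At least half of the mass of $g$ lies in $\{|v|<|w|/2\}$, so the left side is at least $|w|^2/8$. Hence $|w|^2\lesssim(1+J)X\lesssim|w|\delta(1+J)^{3/2}$, and the lemma follows.
\end{proof}

We can now show that the backward trajectories are heated very little.

\begin{lemma}\label{l:heating}
In the setting of Section \ref{s:adjoint}, suppose $|v_0|\le1$, and let $K=1+\log(1/\lambda)$. Then $Y\lesssim K^{1/5}$.
\end{lemma}

\begin{proof}
Let $R_0\ge2$. Call $w$ \emph{fast} at $(s,x)$ if $|w|\ge R_0$ and $|w|^2\ge8m(s,x)$. By \eqref{e:dual},
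\[
y'=2\iint\mu\tr\bar a=4\iiint|v-w|^{\gamma+2}f(w)\mu(v)\dd w\dd v\dd x .
\]
If $w$ is not fast, or if $|w|\le2|v|$, then $|v-w|\le R_0+3\sqrt m+3|v|$, and we use \eqref{e:basic}. For all other $w$, we have $|v-w|^{\gamma+2}\lesssim|w|^2$. Thus
\[
y'\lesssim F(R_0^2+y)+\iint_{\rm fast}|w|^2\rho f\dd w\dd x .
\]
Since $y(0)\le5$, Gr\"onwall's inequality gives
\begin{equation}\label{e:Ysplit}
Y\lesssim R_0^2+\sum_{R=2^jR_0,\ j\ge0}R^2\,\Gamma_R .
\end{equation}
Here $\Gamma_R$ is the mass, for the measure $\rho f\dd w\dd x\dd s$, of the set where $w$ is fast and $R\le|w|<2R$.

Fix $R$ and let $\eta=R^{-15r'}$. We cover this set by five regions and estimate the mass of each, using $\int\rho\dd x=1$ and $\int_{B_{2R}}f\dd w\lesssim FR^3$.
\begin{enumerate}[(1)]
\item Where $s\le\eta$, the mass is $\lesssim R^3\int_0^{\min\{\eta,t_0\}}F\dd s\lesssim R^3\eta^{1/r'}$.
\item Where $\xx\ge1/\eta$, it is $\lesssim R^3\eta^2Y$, by \eqref{e:Hdec}.
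\item Where $s>\eta$ and $\delta\le\eta^3$, Lemma \ref{l:sphere} gives
\[
1\lesssim\eta^2\Big(1+R^3\int\frac{a(v-w)\nabla g\cdot\nabla g}{g}\dd v\Big).
\]
The integral of the last quotient against $\rho f\dd v\dd w\dd x$, over all $v,w,x$, is exactly $\cD(s)$. By \eqref{e:sD}, the mass is therefore
\[
\lesssim\eta^2R^3\int_0^{t_0}\big(F+\eta^{-1}s\cD\big)\dd s\lesssim R^3\eta\,(Y+K).
\]
\item Where $\delta>\eta^3$ and $\rho\ge\eta^{-21}$, we have $\rho\le\eta\rho^{4/3}\delta^2$. Let $P(s)\le1$ be the integral of $\rho(s,\cdot)$ over the set of such $x$. Then $\int P\dd s\lesssim\eta Y$ by \eqref{e:serre}, so the mass is
\[
\lesssim R^3\int FP\dd s\lesssim R^3\Big(\int P\dd s\Big)^{1/r'}\lesssim R^3\eta^{1/r'}Y .
\]
\item Where $\rho<\eta^{-21}$ and $\xx<1/\eta$, the mass is $\lesssim\eta^{-25}R^{-k}$ for every $k$, by Lemma \ref{l:moments}.
\end{enumerate}
With $k=375r'+12$, these estimates give $\Gamma_R\lesssim R^{-12}(Y+K)$. Now \eqref{e:Ysplit} becomes
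\[
Y\lesssim R_0^2+R_0^{-10}(Y+K).
\]
Since $Y$ is finite, we conclude by taking $R_0$ to be a large multiple of $K^{1/10}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lower}]
Fix $T'<T$, and let $\ell>0$ be the infimum of $\min\{f,1\}$ on $[0,T']\times\R^3\times B_1$. By \eqref{e:elliptic}, condition \eqref{e:lambda} holds for all $t_0\le T'$ with some $\lambda\approx\ell$. Let $K=1+\log(1/\lambda)$.

Take $t_0\in(0,T']$, $x_0\in\R^3$, and $|v_0|\le1$. At least half of the mass of $\mu_{t_0}$ lies in $\{\vv^2\le2Y\}$. Since $\cL f\ge0$, it follows from \eqref{e:dual}, \eqref{e:data}, and Lemma \ref{l:heating} that
\[
\iint f(t_0)\mu_0\ge\iint f(0)\mu_{t_0}\ge\frac{\delta_0}2\exp\big(-(2Y)^{5/2}/\delta_0\big)\ge\exp(-CK^{1/2}).
\]
Let $\mu_0$ concentrate at $(x_0,v_0)$, and take the infimum over $(t_0,x_0,v_0)$. We get $\log(1/\ell)\lesssim K^{1/2}$, that is, $K\lesssim K^{1/2}$. Hence $K\lesssim1$, uniformly in $T'$.
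\end{proof}

\section{Upper bounds}\label{s:upper}

\subsection{The case $r>1$}
By Proposition \ref{p:lower}, we may now use \eqref{e:lambda} and Lemma \ref{l:form} on all of $[0,T)$, with $\lambda,\ell\approx1$.

\begin{proposition}\label{p:upper}
Under (A) or (B), we have $f\lesssim\vv^{-9}$ on $[0,T)\times\R^6$.
\end{proposition}

\begin{proof}
The proof has four steps. Throughout, $R$ is a large number, and implied constants do not depend on it.

\subsubsection*{Step 1: The barrier}
Let $R\ge\int_0^TF^r\dd t$, and define
\[
\alpha=R^{3r},\qquad\psi(t,v)=\alpha\Big(R+\int_0^tF^r-\vv\Big),\qquad\Phi=\vv^{-9}+e^\psi .
\]
For large $R$, the barrier has the following properties:
\begin{itemize}
\item $\Phi$ is increasing in $t$, and $|\nabla\log\Phi|\le\alpha$;
\item $\psi\ge\alpha R/2$ if $\vv\le R/2$, and $\psi<0$ if $\vv>2R$;
\item $\Phi\le2\vv^{-9}$ if $\vv\ge3R$;
\item $f(0)\le\Phi(0)/32$, by \eqref{e:data}.
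\end{itemize}
It suffices to prove that $f\le\Phi$ once $R$ is large enough. Suppose this fails. The function $t\mapsto\sup_{x,v}f/\Phi$ is continuous, so there is a first time $t_0>0$ at which it equals one. Choose $(x_0,v_0)$ with
\[
f(t_0,x_0,v_0)\ge\tfrac34\Phi_0,\qquad\Phi_0:=\Phi(t_0,v_0).
\]
On $[0,t_0]$ we have $f\le\Phi$, and we claim that
\begin{equation}\label{e:aup}
\tr\bar a\lesssim F(R+|v|)^2 .
\end{equation}
The region $|v-w|\le6R+2|v|$ is controlled by \eqref{e:basic}. Outside it, $f(w)\le2\ww^{-9}$ and $|v-w|^{\gamma+2}\lesssim|w|^2$, which proves the claim.

\subsubsection*{Step 2: A weighted $L^p$ estimate}
Let $p\ge4$. Let $\chi(v)$ be a standard cutoff, equal to one on $B_{3R}$ and supported in $B_{4R}$. Put
\[
\omega=(1+e^\psi)^{-p/2},\qquad\phi=\xx^{-4},\qquad\cE(t)=\iint f^p\chi^2\omega\phi\dd x\dd v .
\]
We show that, for every $k$ and all $R$ large enough depending on $p$,
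\begin{equation}\label{e:Lp}
\cE(t)\lesssim R^{-k}\qquad\text{for }t\le t_0 .
\end{equation}

Write $G=f^{p/2}$, $\xi=\chi\sqrt\omega$, and $u=G\xi$. We use $\bar b_i=\partial_j\bar a_{ij}$ and $\nabla\cdot\bar b=-\bar c$ to integrate by parts in $v$, and then apply Young's inequality:
\begin{align*}
p\int\xi^2f^{p-1}\nabla\cdot(\bar a\nabla f-\bar bf)
&=-\frac{4(p-1)}p\int\xi^2\bar a\nabla G\cdot\nabla G-8\int\xi G\,\bar a\nabla G\cdot\nabla\xi\\
&\qquad-\int G^2\,\bar a:D^2(\xi^2)+(p-1)\int\bar cu^2\\
&\le-\frac12\int\bar a\nabla u\cdot\nabla u+p\int\bar cu^2+C\int f^p|\bar a|\big(|\nabla\xi|^2+\xi|D^2\xi|\big).
\end{align*}
Apply Lemma \ref{l:form} with $\eps=1/(4p)$. On $B_{4R}$ we have
\[
R^{-3}I\lesssim\bar a\lesssim FR^2I,\qquad|\nabla\xi|^2+\xi|D^2\xi|\lesssim\alpha^2\omega,\qquad|v\cdot\nabla_x\phi|\lesssim R\phi .
\]
It follows that
\[
\cE'\le\int\phi\Big[-cR^{-3}\int|\nabla u|^2+C\big(R^{3(r-1)}F^r+\alpha^2R^2F\big)\int_{B_{4R}}f^p\omega+\int f^p\chi^2\partial_t\omega\Big]\dd x .
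\]

Let $\Lambda=R^n$, where $n\ge1$ will depend only on $r$. For fixed $(t,x)$, let $\Xi=\{v:f>\Lambda\}$. On $\Xi$ we have $\Phi>2$, hence $\psi>0$. Therefore $\chi=1$ and $\partial_t\omega\le-\alpha F^r\omega$ on $\Xi$. Since $\partial_t\omega\le0$ everywhere,
\[
\int f^p\chi^2\partial_t\omega\le-\alpha F^r\int_\Xi u^2,\qquad\int_{B_{4R}}f^p\omega\le\int_\Xi u^2+\Lambda^{p-1}\int f\omega .
\]
We now absorb the positive multiples of $\int_\Xi u^2$. For large $R$, we have $C(R^{3(r-1)}+1)\le\alpha$. This disposes of the term with $F^r$, and also of the term with $\alpha^2R^2F$ when $F^{r-1}\ge\alpha^2R^2$.

In the remaining case, $F\le(\alpha R)^{2/(r-1)}$. By \eqref{e:basic}, $|\Xi|\lesssim FR^3/\Lambda$. The H\"older and Sobolev inequalities then give
\[
\alpha^2R^2F\int_\Xi u^2\lesssim\alpha^2R^2F\Big(\frac{FR^3}{\Lambda}\Big)^{2/3}\int|\nabla u|^2\le R^{-4}\int|\nabla u|^2,
\]
if $n=n(r)$ is large enough. The gradient term absorbs this. In all cases, for an exponent $n_1=n_1(p,r)$,
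\[
\cE'\lesssim R^{n_1}F^r\iint f\omega\phi,\qquad\cE(0)\lesssim\iint f(0)\omega(0)\phi .
\]
Now $\omega\le e^{-\alpha R}$ where $\vv\le R/2$, and $\omega\le1$ elsewhere. By Lemma \ref{l:moments}, $\iint f\omega\phi$ decays faster than any power of $R$. This proves \eqref{e:Lp}.

\subsubsection*{Step 3: A level set of $f$ is not too small}
Define
\[
P=(2+\Phi_0)(R+|v_0|),\qquad\tau=P^{-(6r+3)r'},\qquad t_1=\max\{t_0-\tau,0\}.
\]
For $t\le t_0$ and $|v-v_0|\le2/\alpha$, we have $f\le\Phi\le8\Phi_0$. Together with \eqref{e:aup} and \eqref{e:basic} for $d=1/\alpha$, this shows that, for $|v-v_0|\le1/\alpha$,
\[
\bar c+\alpha^2\tr\bar a\le K(t):=CP^{6r+2}F(t),\qquad\text{and}\qquad\int_{t_1}^{t_0}K\dd t\lesssim P^{-1}.
\]
On $[t_1,t_0]\times\R^3\times B_{1/\alpha}(v_0)$, consider
\[
h=\frac f{\Phi_0}-\frac14-8\alpha^2|v-v_0|^2-16\int_{t_1}^tK .
\]
Then $\cL h\le8\bar c+16\alpha^2\tr\bar a-16K\le0$ and $h\le8$. Also $h\le-1/4$ when $|v-v_0|=1/\alpha$, and $h(t_0,x_0,v_0)\ge1/4$ for large $R$. Hence $U=(h_+)^3$, extended by zero, is a $C^2$ function of $v$ with $\cL U\le0$ and $U\le2^9$.

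Choose $\mu_0$ so concentrated at $(x_0,v_0)$ that $\iint U(t_0)\mu_0\ge2^{-7}$. By \eqref{e:dual},
\[
\mu_{t_0-t_1}(S)\ge2^{-16},\qquad\text{where }S=\{(x,v):|v-v_0|\le1/\alpha,\ f(t_1,x,v)>\Phi_0/4\}.
\]
If $t_1=0$, then $S$ is empty because $f(0)\le\Phi(0)/32$. So $t_0-t_1=\tau$.

By \eqref{e:aup}, $y'\lesssim F(R^2+y)$, and therefore $Y\lesssim P^2$. By \eqref{e:Hdec}, the set $\{\xx>P^2\}$ has $\mu_\tau$-measure $O(P^{-2})$. Thus $S'=S\cap\{\xx\le P^2\}$ satisfies $\mu_\tau(S')\ge2^{-17}$. For large $R$, \eqref{e:set} now yields
\begin{equation}\label{e:Sbig}
|S'|\ge P^{-n_2},
\end{equation}
where $n_2>0$ depends only on $r$. In particular, $n_2$ does not depend on $p$.

\subsubsection*{Step 4: Conclusion}
Note that $\phi\ge P^{-8}$ on $S'$. Suppose first that $\Phi_0\ge2$. Then $\langle v_0\rangle\le2R$, so $P\le6\Phi_0R$. On $S'$ we have $\chi=1$ and $\omega(t_1)\ge(9\Phi_0)^{-p/2}$. Take $p=2n_2+18$, and apply \eqref{e:Lp} with $k=p/2$:
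\[
|S'|\lesssim P^8\Phi_0^{-p/2}\cE(t_1)\lesssim P^8(\Phi_0R)^{-p/2}\lesssim P^{-n_2-1}.
\]
Suppose instead that $\Phi_0<2$. Then $\langle v_0\rangle>R/2$, so $P\approx\langle v_0\rangle$. On $S'$ we have $\vv\approx P$ and $f(t_1)\gtrsim P^{-9}$. Lemma \ref{l:moments} with $k=n_2+18$ again gives $|S'|\lesssim P^{-n_2-1}$.

Since $P\ge2R$, both cases contradict \eqref{e:Sbig} when $R$ is large. The threshold for $R$ depends only on $\gamma,r,B,\delta_0$.
\end{proof}

\subsection{The case $r=1$}\label{s:r1}
At this endpoint no ellipticity is needed, and a Gaussian barrier suffices.

\begin{proposition}\label{p:r1}
Let $F=1+M_{-\gamma}$, and suppose $\int_0^TF\dd t\le B$. Then $f\lesssim\vv^{-9}$ on $[0,T)\times\R^6$.
\end{proposition}

\begin{proof}
Let $\theta'=C_*F\theta$ with $\theta(0)=1+\log(1/\delta_0)$, where $C_*=C_*(\gamma)$ is chosen below. Then $\theta\lesssim1$ on $[0,T)$. Put $\Phi=\exp(\theta-e^{-\theta}|v|^2)$, so that $f(0)\le\Phi(0)$. We will show that
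\[
f\le2(\Phi+\vv^{-9})\ \text{ on }[0,t_0]\qquad\Longrightarrow\qquad f\le\Phi\ \text{ on }[0,t_0].
\]
The proposition then follows from the continuity in $t$ of $\sup_{x,v}f/(\Phi+\vv^{-9})$. In the rest of the proof, implied constants depend only on $\gamma$.

Let $\sigma^2=20\theta e^\theta$. By assumption, $f\le4e^\theta$ everywhere, and $f(w)\lesssim\ww^{-9}$ for $|w|\ge\sigma$. With $z=v-w$, we have $|v\times z|=|v\times w|\le|v|\min\{|z|,|w|\}$. Hence
\[
v\cdot\bar av\le|v|^2\Big(\int_{|z|\le\sigma}|z|^{\gamma+2}f\dd w+\sigma^{\gamma+2}\int_{|w|\le\sigma}f\dd w+\int_{|w|>\sigma}|w|^2f\dd w\Big)\lesssim F\sigma^2|v|^2 .
\]

Next, we claim that $\bar c\lesssim F\theta$. If $\gamma=-3$, then $\bar c=8\pi f\lesssim F$. If $\gamma>-3$, the region $|z|\le e^{-\theta/(3+\gamma)}$ contributes $O(1)$. There are $O(\theta)$ dyadic shells between this radius and $\sigma$, and each contributes $O(F)$. The region $|z|>\sigma$ contributes at most $\sigma^\gamma\int_{B_\sigma}f+C\lesssim F$. This proves the claim.

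Therefore, if $C_*$ is large,
\[
\frac{(\cL-\bar c)\Phi}{\Phi}=\theta'\big(1+e^{-\theta}|v|^2\big)-4e^{-2\theta}v\cdot\bar av+2e^{-\theta}\tr\bar a-\bar c\ge(\theta'-CF\theta)\big(1+e^{-\theta}|v|^2\big)\ge0 .
\]
On $[0,t_0]$, the functions $f-\Phi$, $\bar c$, and $\vv^{-2}\bar a$ are bounded. Comparing $f-\Phi$ with $\eps e^{C't}(1+|x|^2+|v|^2)$ for a large $C'$, and letting $\eps\to0$, we obtain $f\le\Phi$.
\end{proof}

\section{Continuation of solutions}\label{s:cont}

We use the following facts from \cite[Theorems 1.1, 1.3(ii), 1.4, and 1.5]{HST}. Let $f_{in}$ be admissible.
\begin{enumerate}[(i)]
\item If $0<t_1<t_2<T_*$, then $f$ is smooth on $[t_1,t_2]\times\R^6$ and all the functions $\vv^k\partial^\beta f$ are bounded there. On the same set, $ce^{-C|v|^{2-\gamma}}\le f\le Ce^{-c|v|^2}$ for some $c,C>0$.
\item If $T_*<\infty$, then $\|f(t,x,\cdot)\|_{L^\infty}+\int\vv^5f(t,x,v)\dd v$ is unbounded on $[0,T_*)\times\R^3$.
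\end{enumerate}
In (ii), any moment of order at least $2$ and greater than $3|\gamma|/(5+\gamma)$ would do, and $5$ is such an order for every $\gamma\in[-3,0)$.

\begin{proof}[Proof of Theorems \ref{t:mass}, \ref{t:main}, and \ref{t:minus2}]
Suppose that $T_*<\infty$. Suppose also that either the integral in \eqref{e:criterion} is finite, or $\gamma=-2$ and $M,E,H$ are bounded above. By (i), the function $f(T_*/2+t,x,v)$ satisfies the standing assumptions of Section \ref{s:prelim} with $T=T_*/2$. It also satisfies (A), (B), or the hypothesis of Proposition \ref{p:r1}. Propositions \ref{p:upper} and \ref{p:r1} give $f\le C\vv^{-9}$ on $[T_*/2,T_*)\times\R^6$. The same bound holds on $[0,T_*/2]$ by the Gaussian decay of the solution. This contradicts (ii), and so proves \eqref{e:criterion} and Theorem \ref{t:minus2}.

If $2/r+3/q=5+\gamma$, then $\kappa=3-3/q$, and H\"older's inequality gives $M_\kappa(t)\lesssim\|f(t)\|_{L^\infty_xL^q_v}$. This completes the proof of Theorem \ref{t:main}. Theorem \ref{t:mass} is the case $q=1$, $r=2/(2+\gamma)$.
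\end{proof}

\end{document}
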